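\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{letthm}{Theorem}
\renewcommand{\theletthm}{\Alph{letthm}}
\newtheorem{letcor}[letthm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\frm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\aut}{Aut}
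\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Jac}{Jac}

\title[Singularities admitting non-contracting automorphisms]{Analytic singularities admitting non-contracting automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an automorphism of a complex analytic singularity, contracting or not, forces the singularity to be invariant, in suitable holomorphic coordinates, under the diagonal algebraic group generated by its eigenvalues. More generally, we prove that every analytic singularity has a maximal reductive automorphism group, a result obtained by Hauser and M\"uller for algebraic singularities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

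A single automorphism can determine much of the geometry of a singularity. Favre and Ruggiero~\cite{FR14} proved that a normal surface singularity carrying a contracting automorphism is weighted homogeneous, and asked what happens in higher dimensions. Morvan~\cite{Mor24} extended their theorem to every dimension, without assuming the singularity to be normal or isolated. Closely related results are due to Ornea and Verbitsky, see~\cite{OV26} and the references therein. Contraction is essential to all these proofs. In Morvan's, it guarantees that the Poincar\'e--Dulac normalization converges.

\smallskip

Our purpose is to remove the contraction hypothesis altogether. Throughout, a \emph{singularity} $(Y,0)$ is any germ of complex analytic space, possibly non-reduced. The \emph{eigenvalues} of an automorphism $f$ are those of $df(0)$ on the Zariski tangent space $T_0Y$. A contracting automorphism of a reduced germ has all its eigenvalues of modulus $<1$, see~\cite[\S3]{Mor24}.

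Let us first describe the models. Given $w\in\Z^n$, we say that a convergent power series is \emph{$w$-homogeneous} of degree $d$ if all its monomials $x^\alpha$ satisfy $w\cdot\alpha=d$. A germ defined by such series is invariant under the maps
\[
f_t(x)=(t^{w_1}x_1,\dots,t^{w_n}x_n),\qquad t\in\C^*.
\]
If all the weights are positive, the series are polynomials and the germ is called \emph{weighted homogeneous}. Otherwise the germ may be transcendental. For instance, Whitney's surface
\[
xy(y-x)\big(y-(3+z)x\big)(y-4e^zx)=0
\]
is homogeneous for the weights $(1,1,0)$, but is not isomorphic to any algebraic germ, see~\cite[\S14]{Whi65}.

For $\lambda\in(\C^*)^n$ we set
\[
T_\lambda:=\{t\in(\C^*)^n:\ t^\alpha=1\text{ for all }\alpha\in\Z^n\text{ such that }\lambda^\alpha=1\}.
\]
This is the smallest algebraic subgroup of $(\C^*)^n$ containing $\lambda$. Its dimension is the rank of the multiplicative group generated by $\lambda_1,\dots,\lambda_n$. We let it act diagonally on $\C^n$.

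\begin{letthm}\label{thm:main}
Let $(Y,0)$ be any singularity, and let $f$ be any automorphism of $(Y,0)$, with eigenvalues $\lambda=(\lambda_1,\dots,\lambda_n)$. Then there is an embedding $(Y,0)\subset(\C^n,0)$ in which the ideal of $Y$ is invariant under $T_\lambda$. For any given $k\ge1$, it can be chosen so that $f$ commutes with $T_\lambda$ up to order $k$.

In particular, $Y$ is defined by convergent $w$-homogeneous series for some $w\in\Z^n$ such that $w_i$ is positive, zero or negative according as $|\lambda_i|<1$, $|\lambda_i|=1$ or $|\lambda_i|>1$.
\end{letthm}

When all $|\lambda_i|<1$ this is Morvan's theorem. In that case one may take $k=\infty$, and we recall in Appendix~\ref{sec:contracting} how this yields the additional assertion of~\cite{FR14} on the iterates of $f$. In general one cannot take $k=\infty$, even for a smooth curve. Indeed, a Cremer germ $f(z)=\lambda z+z^2$ is not linearizable (see~\cite[\S11]{Mil06}), and therefore commutes with no non-trivial $\C^*$-action. Thus the formal torus action which is canonically attached to $f$ by the Jordan decomposition may diverge. Theorem~\ref{thm:main} says that some other action, with the same linear part, always converges.

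\smallskip

The same phenomenon holds for all reductive groups. By an \emph{action} (resp.\ a \emph{formal action}) of an algebraic group $G$ on $(Y,0)$ we mean a homomorphism from $G$ to $\aut(Y)$ (resp.\ to the automorphism group $\aut(\widehat Y)$ of the formal completion) that induces a rational representation on each $\cO_{Y,0}/\frm_{Y,0}^k$. The image of an action is called an \emph{algebraic subgroup} of $\aut(Y)$. Reductive groups are not assumed to be connected.

\begin{letthm}\label{thm:reductive}
Let $(Y,0)$ be any singularity.
\begin{enumerate}
\item Let $G\subset\GL(T_0Y)$ be a reductive group whose elements are differentials of automorphisms of $(Y,0)$. Then there is an embedding $(Y,0)\subset(T_0Y,0)$, tangent to the identity, in which the ideal of $Y$ is $G$-invariant.
\item Every formal action of a reductive group on $(Y,0)$ is conjugate to an action, by an element of $\aut(\widehat Y)$ that is tangent to the identity to any prescribed order.
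\item The group $\aut(Y)$ has a reductive algebraic subgroup that contains a conjugate of every reductive algebraic subgroup.
\end{enumerate}
\end{letthm}

The closest earlier result is the theorem of Hauser and M\"uller~\cite{HM89}, which builds on~\cite{Mul86}. They proved the existence of maximal reductive subgroups for \emph{algebraic} singularities. This class includes isolated singularities (see~\cite{Mul99}), and for it Theorems~\ref{thm:main} and~\ref{thm:reductive} follow from their work. For hypersurfaces, Granger and Schulze~\cite{GS06,GS09} obtained a formal structure theorem for logarithmic vector fields, and established its convergence in the weighted homogeneous and in the algebraic case. To our knowledge the case of an arbitrary analytic germ has remained open since~\cite{HM89}, already for $G=\C^*$.

The difficulty is that the formal model of $Y$ is defined by formal series, with no reason to converge, as soon as the weights are not all of the same strict sign. Artin's approximation theorem then approximates each element of the formal group by an automorphism of $Y$, but these automorphisms do not form a group.

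\smallskip

Our proof starts from these approximations, restricted to a maximal compact subgroup $K$. A Baire argument shows that they can be defined on a common ball of radius $r$, where they are $O(r^N)$-close to a linear action for $N$ as large as we please. We then correct them by a Newton iteration. Each step averages over $K$, so no small divisors occur. Averaging does not preserve $Y$, however, and we must repair this by flowing along vector fields tangent to $Y$. These are produced by a division theorem whose constants grow polynomially with the loss of domain, uniformly over all pseudoconvex domains.

Iterated averaging of an approximate homomorphism goes back to Grove, Karcher and Ruh~\cite{GKR74}, and was used by Zung~\cite{Zun03} to linearize proper groupoids. The division theorem is obtained by a classical method, namely solving $\dbar$ along a free resolution (compare~\cite[\S7.6]{Hor90}), combined with Malgrange's results on ideals of smooth functions.

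\smallskip

We state two consequences. The first identifies the condition on the eigenvalues that should replace contraction.

\begin{letcor}\label{cor:criteria}
Let $(Y,0)$ be any singularity.
\begin{enumerate}
\item It carries a non-trivial $\C^*$-action if and only if it has an automorphism with an eigenvalue that is not a root of unity.
\item It is weighted homogeneous if and only if it has an automorphism whose eigenvalues satisfy $\lambda^\alpha\ne1$ for all $\alpha\in\N^n\setminus\{0\}$.
\end{enumerate}
\end{letcor}

No weaker condition on the set of eigenvalues suffices in (b), see Example~\ref{eg:sharp}. We point out that (b), unlike (a), can also be derived from the formal theory and Artin's theorem, because the formal model is then polynomial; compare~\cite{SW81} and~\cite[Theorem~3.5]{GS09}.

The second consequence extends to non-isolated critical points Saito's characterization~\cite{Sai71} of weighted homogeneous functions. We write $\Jac(h)$ for the ideal generated by the partial derivatives of $h$.

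\begin{letcor}\label{cor:saito}
A non-zero germ $h:(\C^n,0)\to(\C,0)$ belongs to $\frm\cdot\Jac(h)$ if and only if, in suitable holomorphic coordinates, it is $w$-homogeneous of non-zero degree for some $w\in\Z^n$.
\end{letcor}

Our method uses that invariance of an ideal linearizes to a question about a coherent sheaf. It gives no information on the following problem.

\begin{question}
Does the group of right-left symmetries of an arbitrary holomorphic map germ have a maximal reductive subgroup?
\end{question}

\section{Jets of automorphisms}\label{sec:jets}

This section collects known facts, see~\cite{Mul86,HM89}. Let $\cO_n$ be the ring of convergent power series in $n$ variables, $\frm$ its maximal ideal, and $\Diff$ the group of germs of biholomorphisms of $(\C^n,0)$. The $k$-jets $j^k\varphi$ of its elements form a linear algebraic group $J_k$. We have $J_1=\GL(n,\C)$, and the kernel of $J_k\to J_1$ is unipotent. For an ideal $I\subset\frm$ we set
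\[
\aut(I):=\{\varphi\in\Diff:\ \varphi^*I=I\},\qquad A_k:=j^k\aut(I)\subset J_k.
\]

If $(Y,0)$ is embedded in dimension $n=\dim T_0Y$, its ideal $I$ lies in $\frm^2$. Every automorphism of $Y$ then extends to an element of $\aut(I)$, and likewise for formal automorphisms. In particular, $A_1$ is the image of $\aut(Y)$ in $\GL(T_0Y)$.

We often use Krull's theorem $I=\bigcap_l(I+\frm^l)$. It implies that the stabilizer of $I$ in $\GL(n,\C)$ is Zariski closed, and that $I$ is closed under coefficientwise convergence in $\cO_n$. Note also that $\varphi^*I\subset I$ implies $\varphi^*I=I$ for $\varphi\in\Diff$, since $\cO_n$ is Noetherian.

\begin{lem}\label{lem:jets}
The group $A_k$ is an algebraic subgroup of $J_k$. It is also the set of $k$-jets of the formal diffeomorphisms that preserve the completion $\widehat I$.
\end{lem}

\begin{proof}
Let $H_l\subset J_l$ be the stabilizer of $I+\frm^{l+1}$. The images in $J_k$ of the groups $H_l$, $l\ge k$, form a decreasing sequence of algebraic subgroups. It is eventually equal to some $\widehat A_k$. Each projection $\widehat A_{k+1}\to\widehat A_k$ is onto, so $\widehat A_k$ is the set of $k$-jets of formal diffeomorphisms preserving $\widehat I$.

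Let $F$ be a column of generators of $I$. Such a diffeomorphism gives a formal solution $(y,M)$ of the analytic system $F(y)=M\cdot F(x)$. By Artin's theorem~\cite{Art68} there is a convergent solution with the same $k$-jet. Hence $\widehat A_k=A_k$.
\end{proof}

Recall Mostow's theorem~\cite{Mos56}, see also~\cite[VIII.4.3]{Hoc81}. A complex linear algebraic group is the semidirect product of its unipotent radical $U$ and a reductive subgroup $L$, called a \emph{Levi subgroup}, and every reductive subgroup is conjugate by an element of $U$ to a subgroup of $L$. We use it in the following form.

\begin{lem}\label{lem:mostow}
Let $H'\to H$ be a surjective morphism of linear algebraic groups with unipotent kernel $U$, and let $G$ be reductive. Every morphism $G\to H$ lifts to $H'$, and any two lifts are conjugate by an element of $U$.
\end{lem}

\begin{proof}
The group $G\times_HH'$ has unipotent radical $U$, and the lifts correspond to its Levi subgroups.
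\end{proof}

\begin{lem}\label{lem:generators}
Let $w\in\Z^n$. An ideal $I$ that is invariant under all the maps $f_t$ is generated by finitely many $w$-homogeneous series.
\end{lem}

\begin{proof}
The $w$-homogeneous components of any $h\in I$ are convergent. They belong to $I+\frm^l$ for every $l$, hence to $I$. The ideal $I'\subset I$ generated by all these components satisfies $I\subset I'+\frm^l$ for every $l$. Thus $I'=I$.
\end{proof}

\section{Division on pseudoconvex domains}\label{sec:division}

We write $B_r$ for the open Euclidean ball of radius $r$ centered at $0\in\C^n$. For an open set $D$ and $\delta>0$ we put
\[
D_\delta:=\{x\in D:\ \dist(x,\C^n\setminus D)>\delta\}.
\]
If $D$ is pseudoconvex, then so is $D_\delta$.

\begin{prop}\label{prop:division}
Let $R$ be a $q\times p$ matrix of holomorphic functions near $0\in\C^n$. There exist $\rho\in(0,1)$, $C>0$ and an integer $b\ge2$ with the following property.

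Let $D\subset B_\rho$ be a pseudoconvex open set, let $\delta\in(0,1)$, and let $v$ be a bounded section over $D$ of the sheaf $R\cdot\cO^p\subset\cO^q$. Then there is a holomorphic map $u:D_\delta\to\C^p$ such that
\[
Ru=v\quad\text{on }D_\delta,\qquad \sup_{D_\delta}|u|\le C\delta^{-b}\sup_D|v|.
\]
\end{prop}

We rely on three classical results. The first two are due to Malgrange~\cite[Chapter~VI, \S1]{Mal66}, and the third to H\"ormander~\cite[Theorem~4.4.2]{Hor90}.
\begin{itemize}
\item[(M1)] The ring of germs of complex valued smooth functions at a point is flat over the ring of real analytic germs, hence over the ring of holomorphic germs.
\item[(M2)] If $P$ is a $q\times p$ matrix of real analytic functions on an open set $\Omega$, then $P\cdot C^\infty(\Omega)^p$ is closed in $C^\infty(\Omega)^q$.
\item[(H)] On a pseudoconvex open subset of $B_1$, every $\dbar$-closed $(0,j)$-form $\omega$ with $L^2$ coefficients, $j\ge1$, equals $\dbar\omega'$ for some form $\omega'$ with $\|\omega'\|_{L^2}\le C_n\|\omega\|_{L^2}$. The constant depends only on $n$.
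\end{itemize}

\begin{proof}
By coherence, there are $\rho\in(0,1)$ and holomorphic matrices $R_0=R,R_1,\dots,R_n$ on $\Omega:=B_{2\rho}$ such that the image sheaf of $R_j$ is the kernel sheaf of $R_{j-1}$ for $1\le j\le n$. By (M1), the same holds for sheaves of smooth functions. Let $\|\cdot\|_m$ denote the $C^m$ norm on $\overline{B_\rho}$. The constants below do not depend on $D$, $\delta$ or $v$.

\smallskip
\noindent{\bf Step 1}. \emph{Smooth division.}
By (M2) and the open mapping theorem, each $R_j$ is an open map from a Fr\'echet space of smooth maps on $\Omega$ onto its image. By partitions of unity, a smooth map lies in this image as soon as it does so locally. Hence for each $m$ there are $m'=m'(m)$ and $C_m$ such that the following holds for all $j$. If a smooth map $\omega$ is supported in $\overline{B_\rho}$ and lies locally in the image of $R_j$, then
\begin{equation}\label{eq:smooth}
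\omega=R_j\omega'\quad\text{for some smooth }\omega'\text{ on }\Omega\text{ with }\|\omega'\|_m\le C_m\|\omega\|_{m'}.
\end{equation}
We apply this to differential forms coefficient by coefficient.

\smallskip
\noindent{\bf Step 2}. \emph{Going up the resolution.}
Put $t:=\delta/(n+3)$ and $D^j:=D_{jt}$. Choose smooth functions $\chi_j$ with compact support in $D^j$, equal to $1$ on $D^{j+1}$, and such that $\|\chi_j\|_m=O(t^{-m})$ for each $m$. Set $m_n:=0$ and $m_{j-1}:=m'(m_j)+1$.

We construct smooth vector valued $(0,j)$-forms $u_j$ on $\Omega$ such that
\[
R_0u_0=\chi_1v,\qquad R_ju_j=\chi_{j+1}\dbar u_{j-1}\quad(1\le j\le n).
\]
The form $u_0$ is given by~\eqref{eq:smooth}. Suppose that $u_{j-1}$ has been constructed. On $D^{j+1}$ the form $R_{j-1}u_{j-1}$ equals $v$ or $\dbar u_{j-2}$, so that $R_{j-1}\dbar u_{j-1}=0$ there. Thus $\chi_{j+1}\dbar u_{j-1}$ lies locally in the image of $R_j$, and~\eqref{eq:smooth} provides $u_j$.

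We use~\eqref{eq:smooth} with $m=m_j$ at the $j$-th stage, and bound the derivatives of $v$ on $D^1$ by Cauchy's inequalities. This gives an integer $b'$ such that
\[
\|u_j\|_{m_j}\le Ct^{-b'}\sup_D|v|\qquad(0\le j\le n).
\]

\smallskip
\noindent{\bf Step 3}. \emph{Going down.}
On the pseudoconvex set $D^{n+2}$ we have $R_0u_0=v$ and $R_ju_j=\dbar u_{j-1}$. Using (H) on this set, we solve successively
\[
\dbar\omega_n=u_n,\qquad \dbar\omega_j=u_j-R_{j+1}\omega_{j+1}\quad(j=n-1,\dots,1).
\]
The right-hand sides are $\dbar$-closed. This is clear for $u_n$, which has top degree. For the others, the relation $R_{j+1}R_{j+2}=0$ gives
\[
\dbar(u_j-R_{j+1}\omega_{j+1})=\dbar u_j-R_{j+1}u_{j+1}=0.
\]
The same computation for $j=0$ shows that $u:=u_0-R_1\omega_1$ is holomorphic on $D^{n+2}$. It satisfies $Ru=v$, and its $L^2$ norm is at most $Ct^{-b'}\sup_D|v|$. The mean value inequality on balls of radius $t$ bounds $u$ on $D^{n+3}=D_\delta$, and the proposition follows with $b=b'+n+2$.
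\end{proof}

\section{Almost invariant ideals}\label{sec:newton}

In this section we fix an ideal $I\subset\frm$ and a column $F=(F_1,\dots,F_q)$ of generators. They generate an ideal sheaf $\cI$ near $0$. Let $R$ be the matrix with $q$ rows whose columns are the vectors $x_i\,\partial F/\partial x_j$ and $F_ie_j$, where $(e_j)$ is the standard basis of $\C^q$. Thus
\begin{equation}\label{eq:R}
Ru=dF\cdot z+M\cdot F,
\end{equation}
where the vector field $z$ and the matrix $M$ depend linearly on $u$, and $z(0)=0$.

Let $\rho$ and $b$ be given by Proposition~\ref{prop:division} for this matrix. We decrease $\rho$ so that $F$ is holomorphic near $\overline{B_\rho}$. We write $|\cdot|_r$ for the supremum norm on $B_r$, and $\|\cdot\|$ for the operator norm. \emph{All constants in this section, including those implicit in the notation $O(\cdot)$, depend only on $F$, $\rho$ and $b$.}

\subsection{Main statement}

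\begin{defi}
A \emph{chart} of radius $r\le\rho/2$ is a holomorphic map $\Phi:B_r\to\C^n$ such that $\Phi(0)=0$ and $\|d\Phi-\id\|\le1/2$ on $B_r$. We denote by $\cI_\Phi$ the ideal sheaf on $B_r$ generated by the components of $F\circ\Phi$.

A \emph{symmetry} of $\Phi$ is a holomorphic map $\sigma:B_s\to B_r$, with $s\le r$ and $\sigma(0)=0$, such that the components of $F\circ\Phi\circ\sigma$ are sections of $\cI_\Phi$.

A \emph{tangent field} on $B_s$ is a holomorphic vector field $\xi$ such that $\xi(0)=0$ and the components of $d(F\circ\Phi)\cdot\xi$ are sections of $\cI_\Phi$.
\end{defi}

A composition of symmetries is a symmetry on any ball $B_s$ where it is defined. The tangent fields on $B_s$ form a vector space.

A chart multiplies distances by a factor between $1/2$ and $3/2$. In particular it is injective, with values in $B_\rho$. By the contraction principle,
\begin{equation}\label{eq:open}
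\Phi\big(B(x,t)\big)\supset B\big(\Phi(x),t/2\big)\quad\text{whenever }B(x,t)\subset B_r.
\end{equation}

\begin{defi}
Let $K\subset\U(n)$ be a compact subgroup and let $0<\eps<r$. A chart $\Phi$ of radius $r$ is \emph{$\eps$-invariant} under $K$ if, for every $g\in K$, it has a symmetry $\sigma:B_{r-\eps}\to B_r$ with $|\sigma-g|_{r-\eps}\le\eps$.
\end{defi}

No regularity of $\sigma$ with respect to $g$ is required. Observe that an $\eps$-invariant chart is $\eps'$-invariant whenever $\eps\le\eps'<r$.

\begin{thm}\label{thm:stability}
There is a constant $\gamma\in(0,1)$ with the following property. Let $K\subset\U(n)$ be a compact subgroup. Let $\Phi_0$ be a chart of radius $r$ which satisfies $\|d\Phi_0-\id\|\le1/4$ on $B_r$ and is $\gamma r^b$-invariant under $K$. Then there is a chart $\Phi$ of radius $r/2$ such that the ideal $\Phi^*I$ is $K$-invariant.
\end{thm}

\subsection{Symmetries close to the identity}

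For $h\in\U(n)$ and a map $a:B_s\to\C^n$, we write $h^*a:=h^{-1}\circ a\circ h$. Suppose that $|a|_s$ and $|a'|_s$ are at most $\kappa\le\delta/2$, and let $g,h\in\U(n)$. Cauchy's inequality for $da$ on $B_{s-\delta/2}$ gives
\begin{equation}\label{eq:compose}
\big[g\circ(\id+a)\big]\circ\big[h\circ(\id+a')\big]
=gh\circ\big(\id+h^*a+a'+O(\kappa^2/\delta)\big)
\end{equation}
on $B_{s-\delta}$.

The next two lemmas allow us to pass between tangent fields and symmetries, at the cost of a quadratic error.

\begin{lem}\label{lem:flow}
Let $\xi$ be a tangent field on $B_s$ with $|\xi|_s\le\delta/2$ and $\delta<s$. Its time-one map $E$ is a symmetry defined on $B_{s-\delta}$, and $E=\id+\xi+O(|\xi|_s^2/\delta)$ there.
\end{lem}

\begin{proof}
For $0\le t\le1$ the flow $E_t$ moves the points of $B_{s-\delta}$ by at most $|\xi|_s$. The estimate follows from Cauchy's inequality for $d\xi$.

By Cartan's Theorem~B we can write $d(F\circ\Phi)\cdot\xi=M\cdot(F\circ\Phi)$ with $M$ holomorphic on $B_s$. The maps $F^t:=F\circ\Phi\circ E_t$ then solve the linear equation $\partial_tF^t=(M\circ E_t)\cdot F^t$. So $F^1$ is the product of a holomorphic matrix with $F^0=F\circ\Phi$.
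\end{proof}

\begin{lem}\label{lem:log}
Let $\Phi$ be a chart of radius $r$, and let $0<\delta<s\le r-\delta$. Let $\tau=\id+a$ be a symmetry defined on $B_s$, with values in $B_{r-\delta}$. Then there is a tangent field $\xi$ on $B_{s-\delta}$ such that
\[
|a-\xi|_{s-\delta}=O\big(\delta^{-b}|a|_s^2\big).
\]
\end{lem}

\begin{proof}
Set $y:=\Phi\circ\tau-\Phi$, so that $y(0)=0$ and $|y|_s\le\frac32|a|_s$. The second derivatives of $\Phi$ are $O(1/\delta)$ on $B_{r-\delta}$, and those of $F$ are bounded on $B_\rho$. By Taylor's formula we have on $B_s$
\begin{align}
y&=d\Phi\cdot a+O(|a|_s^2/\delta),\label{eq:y}\\
F\circ\Phi\circ\tau-F\circ\Phi&=(dF\circ\Phi)\cdot y+Q,\qquad Q=O(|a|_s^2).\label{eq:Q}
\end{align}
The left-hand side of~\eqref{eq:Q} is a section of $\cI_\Phi^{\oplus q}$. Since $y(0)=0$, it follows that $Q\circ\Phi^{-1}$ is a section of the image sheaf of $R$ over $D:=\Phi(B_s)$.

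The set $D$ is pseudoconvex, being biholomorphic to a ball, and $D_{\delta/2}$ contains $\Phi(B_{s-\delta})$ by~\eqref{eq:open}. Proposition~\ref{prop:division} and~\eqref{eq:R} thus give a holomorphic vector field $z$ on $\Phi(B_{s-\delta})$ such that
\[
z(0)=0,\qquad z=O(\delta^{-b}|a|_s^2),\qquad Q\circ\Phi^{-1}\equiv dF\cdot z\pmod{\cI^{\oplus q}}.
\]
By~\eqref{eq:Q}, the map $(dF\circ\Phi)\cdot(y+z\circ\Phi)$ is a section of $\cI_\Phi^{\oplus q}$. In other words,
\[
\xi:=(d\Phi)^{-1}\cdot(y+z\circ\Phi)
\]
is a tangent field. The estimate follows from~\eqref{eq:y} and from $\|(d\Phi)^{-1}\|\le2$.
\end{proof}

\subsection{The Newton step}

\begin{prop}\label{prop:step}
There are constants $c\in(0,1)$ and $C_1\ge1$ with the following property. Let $\Phi$ be a chart of radius $r$ that is $\eps$-invariant under a compact group $K\subset\U(n)$. Suppose that $0<\delta\le r/16$ and $\eps\le c\,\delta^b$.

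Then there is a holomorphic map $\Phi':B_{r-8\delta}\to\C^n$ such that $\Phi'(0)=0$ and $\|d\Phi'-d\Phi\|\le C_1\eps/\delta$. If $\Phi'$ is a chart, then it is $C_1\delta^{-b}\eps^2$-invariant under $K$.
\end{prop}

\begin{proof}
Write $B^j:=B_{r-j\delta}$ and $\eta:=\delta^{-b}\eps^2$. We have
\[
\eps^2/\delta\le\eta\le\eps\le c\,\delta .
\]
Finitely many quantities of size $O(\eps)$ appear below, and their implicit constants do not depend on $c$. We take $c$ so small that all of them are at most $\delta/4$. This allows each use of~\eqref{eq:compose} and of Lemma~\ref{lem:flow}. It also ensures that each of our maps of the form $g+O(\eps)$, with $g\in K$, sends $B^{j+1}$ into $B^j$.

\smallskip
\noindent{\bf Step 1}. \emph{A measurable family of symmetries.}
Partition $K$ into finitely many Borel sets of diameter at most $\eps$. In each of them pick one element, together with a symmetry that approximates it. For $g\in K$, let $\sigma_g$ be the symmetry attached to the set containing $g$. Then $g\mapsto\sigma_g$ takes finitely many values, and on $B^1$ we have
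\[
\sigma_g=g\circ(\id+u_g),\qquad u_g(0)=0,\qquad |u_g|\le2\eps.
\]
Let $dg$ be the Haar probability measure of $K$, and set
\[
v:=\int_Ku_g\,dg.
\]
This map is holomorphic on $B^1$, vanishes at $0$, and is bounded by $2\eps$.

\smallskip
\noindent{\bf Step 2}. \emph{The cocycle equation.}
Fix $h\in K$. For $g\in K$ consider the two symmetries
\[
\alpha_g:=\sigma_{(gh)^{-1}}\circ\sigma_g\circ\sigma_h,\qquad
\beta_g:=\sigma_{(gh)^{-1}}\circ\sigma_{gh}.
\]
By~\eqref{eq:compose} we have on $B^3$
\begin{align*}
\alpha_g&=\id+(gh)^*u_{(gh)^{-1}}+h^*u_g+u_h+O(\eta),\\
\beta_g&=\id+(gh)^*u_{(gh)^{-1}}+u_{gh}+O(\eta).
\end{align*}
Both maps are of the form $\id+O(\eps)$. We apply Lemma~\ref{lem:log} to each of them and subtract the results. This gives a tangent field $\xi_{g,h}$ on $B^4$ such that
\[
u_h+h^*u_g-u_{gh}=\xi_{g,h}+O(\eta).
\]
The pair $(\alpha_g,\beta_g)$ takes finitely many values, on Borel subsets of $K$, and we may assume that $\xi_{g,h}$ depends only on this pair. So $\xi_h:=\int_K\xi_{g,h}\,dg$ is a finite linear combination of tangent fields, and is itself a tangent field. Integrating over $g$ and using the invariance of the Haar measure, we obtain
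\begin{equation}\label{eq:cocycle}
u_h+h^*v-v=\xi_h+O(\eta)\quad\text{on }B^4.
\end{equation}
In particular $\xi_h=O(\eps)$.

\smallskip
\noindent{\bf Step 3}. \emph{Correcting the symmetries.}
Let $E_h$ be the time-one map of $-\xi_h$. By Lemma~\ref{lem:flow} it is a symmetry on $B^5$, equal to $\id-\xi_h+O(\eta)$. By~\eqref{eq:compose} and~\eqref{eq:cocycle}, the symmetry $\tau_h:=\sigma_h\circ E_h$ satisfies
\begin{equation}\label{eq:tau}
\tau_h=h\circ\big(\id+v-h^*v+O(\eta)\big)\quad\text{on }B^6.
\end{equation}

\smallskip
\noindent{\bf Step 4}. \emph{Correcting the chart.}
Set $\theta:=\id+v$. On $B^2$ we have $\|dv\|\le2\eps/\delta\le1/2$. Hence $\theta$ is injective on $B^2$, and $\theta(B^2)\supset B^3$ by~\eqref{eq:open} applied to $\theta$. The inverse $\psi:B^3\to B^2$ fixes $0$ and satisfies
\[
\psi=\id-v\circ\psi=\id-v+O(\eta).
\]
Moreover $\psi\circ\theta=\id$ on $B^4$.

Define $\Phi':=\Phi\circ\psi$. Since $\Phi'-\Phi=O(\eps)$ on $B^3$, Cauchy's inequality gives $\|d\Phi'-d\Phi\|=O(\eps/\delta)$ on $B^8$.

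By~\eqref{eq:compose} and~\eqref{eq:tau} we have $\theta\circ\tau_h=h\circ(\id+v+O(\eta))$ on $B^7$. One more application of~\eqref{eq:compose} yields
\[
\sigma'_h:=\theta\circ\tau_h\circ\psi=h+O(\eta)\quad\text{on }B^8.
\]
Finally, $F\circ\Phi'\circ\sigma'_h=(F\circ\Phi\circ\tau_h)\circ\psi$. The components of this map are sections of the ideal sheaf generated by $F\circ\Phi\circ\psi=F\circ\Phi'$.

Choose $C_1$ larger than the implicit constants in the last two estimates. Then $\sigma'_h$ maps $B_{r-8\delta-C_1\eta}$ into $B^8$. If $\Phi'|_{B^8}$ is a chart, then $\sigma'_h$ is a symmetry of it within distance $C_1\eta$ of $h$. As $h\in K$ was arbitrary, the proof is complete.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:stability}}

Put $\gamma_0:=\min\{c,\,2^{-b-1}/C_1\}$ and $\gamma:=2^{-5b}\gamma_0$. For $j\ge0$ set
\[
r_j:=\big(\tfrac12+2^{-j-1}\big)r,\qquad \delta_j:=2^{-j-5}r,\qquad \eps_j:=\gamma_0\,2^{-j}\delta_j^b.
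\]
Then $r_0=r$, $\eps_0=\gamma r^b$ and $r_{j+1}=r_j-8\delta_j$. We also have $\delta_j\le r_j/16$ and $\eps_j\le c\,\delta_j^b$, as well as
\[
C_1\delta_j^{-b}\eps_j^2\le\eps_{j+1},\qquad
\sum_{j\ge0}C_1\eps_j/\delta_j\le2C_1\gamma_0\le\tfrac14.
\]
Starting from $\Phi_0$, Proposition~\ref{prop:step} therefore produces a sequence of maps $\Phi_j$ on $B_{r_j}$. The last inequality ensures at each stage that $\Phi_j$ is a chart, so that it is $\eps_j$-invariant and the induction can proceed. It also shows that $\Phi_j$ converges uniformly on $B_{r/2}$ to a chart $\Phi$.

Fix $g\in K$, and let $\sigma_j$ be a symmetry of $\Phi_j$ within distance $\eps_j$ of $g$. By~\eqref{eq:open}, the maps $\varphi_j:=\Phi_j\circ\sigma_j\circ\Phi_j^{-1}$ are defined on $B_{r/8}$. They converge uniformly on this ball to $\varphi:=\Phi\circ g\circ\Phi^{-1}$. The germs at $0$ of the components of $F\circ\varphi_j$ belong to $I$, hence so do those of $F\circ\varphi$. Thus $\varphi\in\aut(I)$, which means that $g$ preserves $\Phi^*I$. \qed

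\section{The Main Theorem}\label{sec:main}

Theorems~\ref{thm:main} and~\ref{thm:reductive} follow from the next statement, in which the embedding need not be minimal. We keep the notation of Section~\ref{sec:jets}.

\begin{thm}\label{thm:embedded}
Let $I\subset\frm$ be an ideal and let $G\subset A_1$ be a reductive subgroup. Let $k\ge1$, and let $\iota:G\to A_k$ be a morphism of algebraic groups that lifts the inclusion. Then there exists $\Phi\in\Diff$, tangent to the identity, such that for all $g\in G$
\[
\Phi\circ g\circ\Phi^{-1}\in\aut(I)\qquad\text{and}\qquad j^k(\Phi\circ g\circ\Phi^{-1})=\iota(g).
\]
\end{thm}

\begin{proof}
Let $L$ be a Levi subgroup of $A_1$ containing $G$. Let $K$ be a maximal compact subgroup of $L$; it is Zariski dense in $L$. After a linear change of coordinates we may assume that $K\subset\U(n)$. In these coordinates we fix $F$, $\rho$, $b$ and $\gamma$ as in Section~\ref{sec:newton}.

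\smallskip
\noindent{\bf Step 1}. \emph{Linearization up to order $b$.}
By Lemmas~\ref{lem:jets} and~\ref{lem:mostow}, the inclusion of $L$ lifts to a morphism $\iota_b:L\to A_b$. We view $b$-jets as polynomial maps of degree at most $b$ and, following Cartan, we set
\[
P:=\int_Kg^{-1}\circ\iota_b(g)\,dg.
\]
This map is tangent to the identity, and $j^b(P\circ\iota_b(h))=h\circ P$ for all $h\in K$. Let $\Phi_0$ be the local inverse of $P$. For some $r_*>0$, it is a chart of radius $r_*$ with $\|d\Phi_0-\id\|\le1/4$.

For $g\in K$, choose $\varphi\in\aut(I)$ with $j^b\varphi=\iota_b(g)$. Then $\sigma:=\Phi_0^{-1}\circ\varphi\circ\Phi_0$ is a symmetry of $\Phi_0$ on some ball, and $\sigma(x)-gx$ vanishes to order at least $b+1$ at $0$.

\smallskip
\noindent{\bf Step 2}. \emph{Uniformity in $g$.}
For an integer $m\ge1/r_*$, let $S_m$ be the set of those $g\in K$ for which $\Phi_0$ has a symmetry $\sigma:B_{1/m}\to B_{r_*}$ with
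\[
|\sigma(x)-gx|\le m|x|^{b+1}\quad\text{on }B_{1/m}.
\]
These sets increase with $m$, and their union is $K$ by Step~1. By composing symmetries, we see that for every $m$ there is an $m'$ such that $S_m\cdot S_m\subset S_{m'}$.

By Baire's theorem, the closure of some $S_m$ contains a non-empty open set $V$. Cover $K$ by finitely many translates $g_iV$, and increase $m$ so that all the $g_i$ belong to $S_m$. Then $S_m\cdot S_m$ is dense in $K$, and so is $S_{m'}$.

Let $r<1/m'$. Every $g\in K$ is within distance $r^b$ of an element of $S_{m'}$. Hence there is a symmetry $\sigma$ with $|\sigma-g|_r\le(m'+1)r^{b+1}$. If $r$ is so small that $(m'+1)r\le\gamma$, the restriction of $\Phi_0$ to $B_r$ is therefore $\gamma r^b$-invariant under $K$.

Theorem~\ref{thm:stability} now gives $\Phi_1\in\Diff$ such that $\Phi_1^*I$ is invariant under $K$, and hence under its Zariski closure $L$. Equivalently, $\Phi_1L\Phi_1^{-1}\subset\aut(I)$.

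\smallskip
\noindent{\bf Step 3}. \emph{Adjusting the jets.}
Let $a:=d\Phi_1(0)$. The group $aLa^{-1}$ is a reductive subgroup of $A_1$. By Mostow's theorem there is $\beta\in\aut(I)$ such that $a':=d\beta(0)\,a$ satisfies $a'La'^{-1}\subset L$. These two groups have the same dimension and the same number of components, so they are equal. Thus
\[
\Phi_2:=\beta\circ\Phi_1\circ a'^{-1}
\]
is tangent to the identity, and $\Phi_2L\Phi_2^{-1}\subset\aut(I)$.

The morphisms $g\mapsto j^k(\Phi_2\circ g\circ\Phi_2^{-1})$ and $\iota$ both lift the inclusion $G\subset A_1$. By Lemma~\ref{lem:mostow}, the first is conjugated to the second by the $k$-jet of some $\beta'\in\aut(I)$ tangent to the identity. We take $\Phi:=\beta'\circ\Phi_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Embed $Y$ in $(\C^n,0)$ with $n=\dim T_0Y$, and extend $f$ to $\varphi\in\aut(I)$. Choose linear coordinates in which the semisimple part of $d\varphi(0)$ is $\diag(\lambda)$.

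Let $S\subset A_k$ be the Zariski closure of the group generated by the semisimple part of $j^k\varphi$. It commutes with $j^k\varphi$. It is diagonalizable, so it meets the unipotent kernel of $A_k\to A_1$ trivially, and projects isomorphically onto $T_\lambda$. Apply Theorem~\ref{thm:embedded} to the inverse $\iota:T_\lambda\to S$ of this projection. The ideal $\Phi^*I$ is $T_\lambda$-invariant, and $\Phi^{-1}\circ\varphi\circ\Phi$ commutes with $T_\lambda$ up to order $k$.

For the last assertion, let $\Gamma:=\{\alpha\in\Z^n:\lambda^\alpha=1\}$. Consider the space of all $w\in\R^n$ that are orthogonal to $\Gamma$ and satisfy $w_i=0$ whenever $|\lambda_i|=1$. It is defined over $\Q$, and it contains the vector $(-\log|\lambda_i|)_i$. It therefore contains an integral vector $w$ with the same signs. The corresponding maps $f_t$ belong to $T_\lambda$, and Lemma~\ref{lem:generators} applies.
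\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reductive}]
Part (a) is Theorem~\ref{thm:embedded} with $k=1$, for a minimal embedding.

We prove (b). Let $\bar A_k$ be the group of automorphisms of the $k$-th infinitesimal neighborhood of $0$ in $Y$ that are induced by $\aut(Y)$. It is the image of $A_k$ under a morphism, hence an algebraic group, and $\bar A_1=A_1$. The maps $\bar A_{k+1}\to\bar A_k$ are onto with unipotent kernel. By Lemma~\ref{lem:jets}, their inverse limit is $\aut(\widehat Y)$.

Let $\widehat\mu$ be a formal action of a reductive group $G$. Applying (a) to the image of $G$ in $A_1$, we get an action $\mu_1$ with the same linear part as $\widehat\mu$. Suppose that an action $\mu_k$ agrees with $\widehat\mu$ in $\bar A_k$. By Lemma~\ref{lem:mostow} there is $a_k\in\aut(Y)$, trivial in $\bar A_k$, such that $\mu_{k+1}:=a_k\mu_ka_k^{-1}$ agrees with $\widehat\mu$ in $\bar A_{k+1}$. For each $k$, the products $a_l\cdots a_k$ converge in $\aut(\widehat Y)$ as $l\to\infty$. Their limit is trivial in $\bar A_k$ and conjugates $\mu_k$ to $\widehat\mu$.

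For (c), use (a) to lift a Levi subgroup of $A_1$ to an algebraic subgroup $L\subset\aut(Y)$. Let $H\subset\aut(Y)$ be any reductive algebraic subgroup. By Mostow's theorem, its image in $A_1$ is conjugate to the image of a reductive subgroup $H'\subset L$. By a theorem of M\"uller~\cite{Mul86} (see also~\cite[\S1]{HM89}), two reductive algebraic subgroups of $\aut(Y)$ are conjugate as soon as their images are conjugate in $A_1$. Hence $H$ is conjugate to $H'$.
\end{proof}

\section{Criteria for weighted homogeneity}\label{sec:criteria}

We keep the notation $\Gamma=\{\alpha\in\Z^n:\lambda^\alpha=1\}$.

\begin{proof}[Proof of Corollary~\ref{cor:criteria}]
(a) If some $\lambda_i$ is not a root of unity, then $T_\lambda$ has positive dimension, and Theorem~\ref{thm:main} gives a non-trivial $\C^*$-action. Conversely, a $\C^*$-action that is trivial on $T_0Y$ is unipotent on each $\cO_{Y,0}/\frm_{Y,0}^k$, hence trivial. So in a non-trivial action, the element $2\in\C^*$ has an eigenvalue of modulus $\ne1$.

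(b) If $Y$ is weighted homogeneous, the eigenvalues of $f_{1/2}$ have modulus $<1$ and satisfy the condition. Conversely, suppose that $\Gamma\cap\N^n=\{0\}$. Then the rational subspace spanned by $\Gamma$ meets the closed positive orthant only at $0$. By duality for rational polyhedral cones, some $w\in\Z^n$ with positive entries is orthogonal to $\Gamma$. The corresponding maps $f_t$ lie in $T_\lambda$, and we conclude by Theorem~\ref{thm:main} and Lemma~\ref{lem:generators}.
\end{proof}

\begin{eg}\label{eg:sharp}
Suppose that $\lambda^\alpha=1$ for some $\alpha\in\N^n\setminus\{0\}$. We construct a singularity that is not weighted homogeneous, with an automorphism whose set of eigenvalues is $\{\lambda_1,\dots,\lambda_n\}$. Let
\[
P(p,q):=p^5+q^5+p^3q^3,\qquad h(x,y):=P(x^\alpha,y^\alpha),
\]
and let $Y\subset\C^n\times\C^n$ be defined by $h$. The map $\diag(\lambda,\lambda)$ preserves $h$, and $T_0Y=\C^{2n}$.

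If $Y$ were weighted homogeneous, then $h$ would be a unit times a weighted homogeneous polynomial in suitable coordinates. Euler's relation would give $h\in\Jac(h)$. The map $(x,y)\mapsto(x^\alpha,y^\alpha)$ is flat, so the chain rule and faithful flatness would imply $P\in\Jac(P)$. As $p^3q^3=pP_p+qP_q-5P$, we could then write $p^3q^3=aP_p+a'P_q$. Comparing the terms of degree $4$ and $5$ shows that $a,a'\in\frm^2$. The terms of degree $6$ then give $p^3q^3\in(p^4,q^4)$, which is false.
\end{eg}

\begin{proof}[Proof of Corollary~\ref{cor:saito}]
One implication is Euler's relation. For the other, let $\xi$ be a vector field with $\xi(0)=0$ and $\xi(h)=h$. Its time-one map $\varphi$ satisfies $h\circ\varphi=e\,h$, so it preserves $I:=(h)$.

Choose linear coordinates in which the semisimple part of $d\varphi(0)$ is $\diag(\lambda)$. Then $T_\lambda\subset A_1$. The initial form $h_0$ of $h$ is an eigenvector of $d\varphi(0)$, hence of $\diag(\lambda)$, with eigenvalue $e$. So a monomial $x^\alpha$ of $h_0$ satisfies $\lambda^\alpha=e$, and no non-zero multiple of $\alpha$ lies in $\Gamma$. We can therefore find $w\in\Z^n$ orthogonal to $\Gamma$ with $d:=w\cdot\alpha\ne0$.

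By Theorem~\ref{thm:embedded} and Lemma~\ref{lem:generators}, there is $\Phi$ tangent to the identity such that $(h\circ\Phi)$ is generated by $w$-homogeneous series. This ideal is principal, so by Nakayama's lemma a single one of them, say $h'$, generates it. Thus $h\circ\Phi=u\,h'$ for a unit $u$. Comparing initial forms shows that $h'$ has degree $d$.

Write $u=u_1^d$ with $u_1$ a unit, and set
\[
\Psi(x):=\big(u_1(x)^{w_1}x_1,\dots,u_1(x)^{w_n}x_n\big).
\]
Then $\Psi\in\Diff$ and $h'\circ\Psi=u\,h'$. We conclude that $h\circ\Phi\circ\Psi^{-1}=h'$.
\end{proof}

\appendix

\section{Contracting automorphisms}\label{sec:contracting}

The theorem of Favre and Ruggiero also asserts that $f^N=f_t$ for some $N\ge1$, unless the surface is a cyclic quotient singularity. The Cremer example shows that this part does require a hypothesis on $f$. For completeness we give its counterpart in any dimension. It is a direct consequence of the Poincar\'e--Dulac theorem, in the spirit of~\cite{Mor24,OV26}, and is independent of Sections~\ref{sec:division} to~\ref{sec:main}.

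\begin{prop}\label{prop:contracting}
In Theorem~\ref{thm:main}, suppose that $n\ge1$ and $|\lambda_i|<1$ for all $i$. Then the embedding can be chosen so that $f$ commutes with $T_\lambda$. Let $(f_t)\subset T_\lambda$ be a $\C^*$-action with positive coprime weights. Then one of the following holds:
\begin{enumerate}
\item $f^N=f_t$ for some $N\ge1$ and some $|t|<1$;
\item $(f_t)$ extends to an effective action on $Y$ of $\C^*\times\C^*$ or of $\C^*\times\C$ that commutes with $f$.
\end{enumerate}
\end{prop}

\begin{proof}
Extend $f$ to $\varphi\in\aut(I)$ in a minimal embedding. By the Poincar\'e--Dulac theorem~\cite{RR88}, we may assume that $\varphi=s\circ u$, where $s=\diag(\lambda)$ and $u$ is a polynomial map that has unipotent linear part and commutes with $s$. Then $u$ commutes with $T_\lambda$. The factorization $j^k\varphi=j^ks\cdot j^ku$ is the Jordan decomposition, so both factors lie in $A_k$ for every $k$. Hence $s$, $u$ and $T_\lambda$ preserve $I$.

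The map $u$ acts unipotently on each finite-dimensional space of weighted homogeneous polynomials. It is thus the time-one map of an algebraic action $(u^\tau)_{\tau\in\C}$, which preserves $I$ and commutes with $T_\lambda$.

If $\dim T_\lambda\ge2$, we obtain (b) with $\C^*\times\C^*$. If $u|_Y\ne\id$, we obtain (b) with $\C^*\times\C$. In the remaining case $f=s|_Y$ and $(f_t)$ is the identity component of $T_\lambda$, which gives (a).
\end{proof}

\begin{rmk}
Suppose that $Y$ is a normal surface and that (b) holds. The second factor then acts non-trivially on the curve $(Y\setminus\{0\})/\C^*$, and fixes the points that correspond to exceptional orbits. So this curve is rational and there are at most two exceptional orbits. By~\cite{OW71}, the exceptional divisor of the minimal resolution is a chain of rational curves, and $Y$ is a cyclic quotient singularity.
\end{rmk}

\begin{thebibliography}{GKR74}

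\bibitem[Art68]{Art68}
M.~Artin.
\newblock On the solutions of analytic equations.
\newblock {\em Invent. Math.}, 5:277--291, 1968.

\bibitem[FR14]{FR14}
C.~Favre and M.~Ruggiero.
\newblock Normal surface singularities admitting contracting automorphisms.
\newblock {\em Ann. Fac. Sci. Toulouse Math. (6)}, 23(4):797--828, 2014.

\bibitem[GKR74]{GKR74}
K.~Grove, H.~Karcher, and E.~A. Ruh.
\newblock Jacobi fields and Finsler metrics on compact Lie groups with an application to differentiable pinching problems.
\newblock {\em Math. Ann.}, 211:7--21, 1974.

\bibitem[GS06]{GS06}
M.~Granger and M.~Schulze.
\newblock On the formal structure of logarithmic vector fields.
\newblock {\em Compos. Math.}, 142(3):765--778, 2006.

\bibitem[GS09]{GS09}
M.~Granger and M.~Schulze.
\newblock Initial logarithmic Lie algebras of hypersurface singularities.
\newblock {\em J. Lie Theory}, 19(2):209--221, 2009.

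\bibitem[HM89]{HM89}
H.~Hauser and G.~M\"uller.
\newblock Algebraic singularities have maximal reductive automorphism groups.
\newblock {\em Nagoya Math. J.}, 113:181--186, 1989.

\bibitem[Hoc81]{Hoc81}
G.~P. Hochschild.
\newblock {\em Basic theory of algebraic groups and Lie algebras}.
\newblock Graduate Texts in Mathematics 75. Springer, 1981.

\bibitem[H\"or90]{Hor90}
L.~H\"ormander.
\newblock {\em An introduction to complex analysis in several variables}.
\newblock North-Holland, third edition, 1990.

\bibitem[Mal66]{Mal66}
B.~Malgrange.
\newblock {\em Ideals of differentiable functions}.
\newblock Oxford University Press, 1966.

\bibitem[Mil06]{Mil06}
J.~Milnor.
\newblock {\em Dynamics in one complex variable}.
\newblock Annals of Mathematics Studies 160. Princeton University Press, third edition, 2006.

\bibitem[Mor24]{Mor24}
K.~Morvan.
\newblock Singularities admitting contracting automorphisms.
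\newblock arXiv:2412.11583, 2024.

\bibitem[Mos56]{Mos56}
G.~D. Mostow.
\newblock Fully reducible subgroups of algebraic groups.
\newblock {\em Amer. J. Math.}, 78:200--221, 1956.

\bibitem[M\"ul86]{Mul86}
G.~M\"uller.
\newblock Reduktive Automorphismengruppen analytischer $\C$-Algebren.
\newblock {\em J. Reine Angew. Math.}, 364:26--34, 1986.

\bibitem[M\"ul99]{Mul99}
G.~M\"uller.
\newblock Symmetries of surface singularities.
\newblock {\em J. London Math. Soc. (2)}, 59(2):491--506, 1999.

\bibitem[OV26]{OV26}
L.~Ornea and M.~Verbitsky.
\newblock Coherent sheaves on subvarieties in Hopf manifolds.
\newblock arXiv:2606.06072, 2026.

\bibitem[OW71]{OW71}
P.~Orlik and P.~Wagreich.
\newblock Isolated singularities of algebraic surfaces with $\C^*$ action.
\newblock {\em Ann. of Math. (2)}, 93:205--228, 1971.

\bibitem[RR88]{RR88}
J.-P. Rosay and W.~Rudin.
\newblock Holomorphic maps from $\C^n$ to $\C^n$.
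\newblock {\em Trans. Amer. Math. Soc.}, 310(1):47--86, 1988.

\bibitem[Sai71]{Sai71}
K.~Saito.
\newblock Quasihomogene isolierte Singularit\"aten von Hyperfl\"achen.
\newblock {\em Invent. Math.}, 14:123--142, 1971.

\bibitem[SW81]{SW81}
G.~Scheja and H.~Wiebe.
\newblock Zur Chevalley-Zerlegung von Derivationen.
\newblock {\em Manuscripta Math.}, 33(2):159--176, 1980/81.

\bibitem[Whi65]{Whi65}
H.~Whitney.
\newblock Local properties of analytic varieties.
\newblock In {\em Differential and combinatorial topology}, pages 205--244. Princeton University Press, 1965.

\bibitem[Zun03]{Zun03}
N.~T. Zung.
\newblock Linearization of proper groupoids.
\newblock arXiv:math/0301297, 2003.

\end{thebibliography}

\end{document}
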